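\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\let\pa\partial
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\dv}{div}

\title[Viscous shallow water flow]{Viscous shallow water flow without the Bresch--Desjardins relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional viscous shallow water equations with surface tension and bottom friction, keeping the stress tensor that results from the free surface Navier--Stokes equations. This tensor violates the Bresch--Desjardins relation, on which the large data theory for degenerate viscosities rests. We prove that global weak solutions exist for all periodic initial data of finite energy, dry regions included. The result extends to Navier--Stokes--Korteweg systems with friction in two and three dimensions, whose viscosity may be anisotropic and need not satisfy any algebraic relation. The proof uses an approximate entropy which grows at most linearly in time. We also obtain a weaker existence result without friction, and weak-strong uniqueness under laminar friction.
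\end{abstract}

\maketitle

\section{Introduction}

Rivers, tidal currents and coating films are thin compared with their horizontal extent. They are therefore described by depth-averaged equations for the height $\rho$ and the mean velocity $u$. If viscosity is retained in the averaging, one arrives at a compressible Navier--Stokes system whose viscosity vanishes where the bottom falls dry. Such models were derived by Gerbeau and Perthame \cite{GP} in one horizontal dimension and by Marche \cite{Ma} in two. They also describe thin films with strong slip, cf.\ \cite{MWW}. In two dimensions the viscous stress is
\begin{equation}\label{stress}
2\nu\rho\,(Du+\dv u\,I),\qquad Du=\tfrac12(\nabla u+\nabla u^T).
\end{equation}

The analytical results on such systems fall into two groups. The first consists of local solutions and solutions near equilibrium (cf.\ \cite{DD}, \cite{Ha}) and of global solutions in one dimension (cf.\ \cite{KLN}, \cite{GL}). The second concerns large data in several dimensions, for stresses $2\mu(\rho)Du+\lambda(\rho)\dv u\,I$ with
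\begin{equation}\label{BD}
\lambda(\rho)=2\big(\rho\mu'(\rho)-\mu(\rho)\big).
\end{equation}
This relation yields an additional exact entropy, which goes back to Bresch, Desjardins and Lin \cite{BDL}. Bresch and Desjardins \cite{BD1}, \cite{BD2} used it to construct weak solutions for shallow water flow with friction and the stress $2\nu\rho Du$. Friction was removed by Vasseur and Yu \cite{VY} and by Li and Xin \cite{LX}, and in the presence of surface tension by Antonelli and Spirito \cite{AS}. Nonlinear viscosities satisfying \eqref{BD} are treated in \cite{BVY}.

For $\mu=\nu\rho$, relation \eqref{BD} forces $\lambda=0$. Hence none of the results in the second group applies to \eqref{stress}. Whether the model as derived has global weak solutions is a long-standing question; we refer to \cite{Br} for a survey of the field. We are not aware of an earlier answer for general large data, with or without surface tension and friction.

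In this paper we answer the question when these two effects are present, as they are in the model of \cite{Ma}. The closest results are \cite{BD1} and \cite{AS}. In contrast to these works we replace \eqref{BD} by upper and lower bounds on the viscosity. Moreover the initial data need only have finite energy. Neither $\nabla\sqrt{\rho_0}\in L^2$ nor $\log\rho_0\in L^1$ is required. The case without surface tension is not covered, and without friction we obtain the momentum balance only away from the dry set.

The guiding idea is due to Burger, Hittmeir, Ranetbauer and Wolfram \cite{BHRW}. The terms of their pedestrian model call for different entropies, so that no exact gradient flow structure is available. They choose a compromise between these entropies and absorb the mismatch by Young's inequality. The resulting functional grows at most linearly in time, and its degenerate dissipation still gives compactness. Here the compromise consists in replacing $\log\rho$ by $\log(1+\rho)$ in the cross term $\int\rho u\cdot\nabla\log\rho$ of the Bresch--Desjardins entropy. Cross terms of this kind are also classical near equilibrium, cf.\ \cite{MN}. The mismatch is absorbed by the capillary term, with the help of an identity from thin film theory \cite{DGG}. As in \cite{BHRW}, no regularization of order higher than two is needed.

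Section \ref{s:model} introduces the model. Section \ref{s:basic} contains the entropy estimate and a compactness lemma. Global existence is proved in Section \ref{s:main} and weak-strong uniqueness in Section \ref{s:ws}.

\section{Mathematical modelling}\label{s:model}

Throughout, $\Omega=\mathbb{T}^d$ with $d\in\{2,3\}$ and $Q_T=\Omega\times(0,T)$. We write $(\nabla u)_{ik}=\pa_ku_i$ and take the divergence of a matrix row by row.

\subsection{The shallow water model}
For $d=2$ the model of \cite{Ma} has the form
\begin{equation}\label{SW}
\begin{aligned}
\pa_t\rho+\dv(\rho u)&=0,\\
\pa_t(\rho u)+\dv(\rho u\otimes u)+g\rho\nabla\rho
&=2\nu\dv\big(\rho(Du+\dv u\,I)\big)+\kappa\rho\nabla\Delta\rho\\
&\quad-f(\rho,u)-\rho\nabla V-\rho Ju .
\end{aligned}
\end{equation}
The constants $g,\nu,\kappa>0$ stand for gravity, viscosity and surface tension. The potential $V$ accounts for the topography and the skew-symmetric matrix $J$ for the Coriolis force. The friction has a laminar and a turbulent part,
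\begin{equation}\label{friction}
f(\rho,u)=a(\rho)u+b(\rho)|u|u .
\end{equation}
Typical coefficients are
\begin{equation}\label{ab}
a(\rho)=\frac{k_l}{1+k_l\rho/(3\nu)},\qquad b(\rho)=\frac{k_t\rho}{(1+k_l\rho/(3\nu))^2},\qquad k_l,k_t\ge0 .
\end{equation}

\subsection{The general model}
We shall study the Navier--Stokes--Korteweg system
\begin{equation}\label{sys}
\pa_t\rho+\dv(\rho u)=0,\qquad \pa_t(\rho u)+\dv(\rho u\otimes u)=\dv\Pi+G,
\end{equation}
where
\begin{gather*}
\Pi=\A(\rho)Du+\kappa K-p(\rho)I,\qquad G=-f(\rho,u)-\rho\nabla V-\rho Ju,\\
K=\big(\rho\Delta\rho+\tfrac12|\nabla\rho|^2\big)I-\nabla\rho\otimes\nabla\rho .
\end{gather*}
Note that $\dv K=\rho\nabla\Delta\rho$. Our assumptions, with constants $c_0,C_0>0$, are the following.
\begin{itemize}
\item[(A1)] $\A(\rho)$ is a self-adjoint linear map on symmetric matrices, continuous in $\rho\ge0$, with
\[c_0\frac{\rho^2}{1+\rho}|D|^2\le\A(\rho)D:D\le C_0\,\rho(1+\rho)|D|^2 .\]
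\item[(A2)] $\kappa>0$, $V\in C^2(\Omega)$, $J$ is a constant skew-symmetric matrix, and $p(\rho)=p_0\rho^\gamma+q(\rho)$ with $p_0>0$, $\gamma>1$, $q\in C^1_c((0,\infty))$.
\item[(A3)] $f$ is given by \eqref{friction}, where $a,b\ge0$ are continuous on $[0,\infty)$ and $a+b\le C_0(1+\rho)$.
\end{itemize}
The main theorem also requires some friction near the dry set:
\begin{itemize}
\item[(F)] $a(\rho)\rho^{-1}+b(\rho)\rho^{-3/2}\to\infty$ as $\rho\to0$.
\end{itemize}
System \eqref{SW} with \eqref{ab} satisfies all four assumptions if $k_l+k_t>0$. The Ch\'ezy law, in which $b$ is a positive constant, is covered as well. Assumption (A1) includes the stresses $2\nu\rho^\alpha Du+\lambda_0\rho^\beta\dv u\,I$ for all $\alpha,\beta\in[1,2]$ and $\lambda_0\ge0$.

We record two consequences of (A1) and (A3):
\begin{equation}\label{Sf}
\begin{aligned}
|\A(\rho)Du|^2&\le C_0\,\rho(1+\rho)\,\A(\rho)Du:Du,\\
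|f|&\le a^{1/2}(f\cdot u)^{1/2}+b^{1/3}(f\cdot u)^{2/3}.
\end{aligned}
\end{equation}

\section{Basic properties}\label{s:basic}

\subsection{Energy}
Let $H(\rho)=\rho\int_0^\rho p(s)s^{-2}\,ds$. Then
\[H(\rho)=\frac{p_0}{\gamma-1}\rho^\gamma+O(\rho),\qquad H''(\rho)=\frac{p'(\rho)}{\rho}\ge p_0\gamma\rho^{\gamma-2}-C .\]
The energy and its dissipation are
\begin{align*}
E&=\int_\Omega\tfrac12\rho|u|^2+H(\rho)+\tfrac\kappa2|\nabla\rho|^2+\rho V\,dx,\\
\mathcal R&=\int_\Omega\A(\rho)Du:Du+f(\rho,u)\cdot u\,dx .
\end{align*}
Smooth solutions conserve mass and satisfy $\frac{dE}{dt}+\mathcal R=0$. This bounds $\nabla\rho$ in $L^2$, which does not suffice to pass to the limit in $\nabla\rho\otimes\nabla\rho$.

\subsection{Entropy functional}
Suppose that the momentum equation in \eqref{SW} is tested with $\nabla\varphi(\rho)$. The capillary term yields the dissipation $\rho\varphi'|\nabla^2\rho|^2$ if $\rho\varphi'$ is concave. This absorbs the viscous term if $\varphi'\le C$. The convective term is controlled by $\mathcal R$ if $\varphi'\le C/\rho$. These three requirements lead us to
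\[\varphi=\log(1+\rho),\qquad w=\rho\varphi'=\frac{\rho}{1+\rho},\qquad W=\int_0^\rho w(s)\,ds .\]
Since $w$ is increasing and concave, $\frac12\rho w\le W\le\rho w$. Moreover
\begin{equation}\label{N}
|\nabla^2\varphi|\le\frac{N}{1+\rho},\qquad|\nabla\varphi|^2\le N,\qquad\text{where }N:=|\nabla^2\rho|+\frac{|\nabla\rho|^2}{1+\rho}.
\end{equation}
For a small constant $\sigma>0$ we define the entropy
\[\mathcal E=E+\sigma\mathcal F,\qquad \mathcal F=\int_\Omega\rho u\cdot\nabla\varphi\,dx .\]
Note that $|\mathcal F|\le\frac12\|\sqrt\rho\,u\|_{L^2}\|\nabla\rho\|_{L^2}$, so that $\mathcal E$ is finite whenever $E$ is. The dissipated quantities are
\[\mathcal Q=\int_\Omega w|\nabla^2\rho|^2+\frac{|\nabla\rho|^4}{(1+\rho)^2}\,dx,\qquad
\mathcal D=\mathcal Q+\int_\Omega\rho w|\nabla u|^2+\frac{\rho^{\gamma-1}}{1+\rho}|\nabla\rho|^2\,dx .\]
Since $d\le3$, we have $H^2\subset L^\infty\cap W^{1,6}$. The identities in the next two proofs therefore extend by density from smooth functions to $0\le\rho\in H^2$ and $u\in H^1$.

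\begin{lemma}\label{l:cap}
Let $0\le\rho\in H^2(\Omega)$. Then
\[\mathcal Q\le32\int_\Omega K:\nabla^2\varphi\,dx\qquad\text{and}\qquad\|N\|_{L^2}\le5\|\Delta\rho\|_{L^2}.\]
\end{lemma}

\begin{proof}
Let $Z=|\nabla\rho|^2\Delta\rho+2\nabla\rho\cdot\nabla^2\rho\nabla\rho$, so that $|Z|\le4|\nabla\rho|^2|\nabla^2\rho|$. For a smooth function $k$, integration of $\dv(k(\rho)|\nabla\rho|^2\nabla\rho)$ gives
\begin{equation}\label{ibp}
\int_\Omega k'(\rho)|\nabla\rho|^4\,dx=-\int_\Omega k(\rho)Z\,dx .
\end{equation}
From $\dv K=\rho\nabla\Delta\rho$ and $\rho\nabla\varphi=\nabla W$ we get
\[\mathcal K:=\int_\Omega K:\nabla^2\varphi\,dx=\int_\Omega\Delta\rho\,\Delta W\,dx=\int_\Omega\nabla^2\rho:\nabla^2W\,dx .\]
We add the second integral to twice the third and use \eqref{ibp} with $k=w'$. This gives the identity of \cite{DGG},
\[3\mathcal K=\int_\Omega w\big(|\Delta\rho|^2+2|\nabla^2\rho|^2\big)+\frac{2|\nabla\rho|^4}{(1+\rho)^3}\,dx .\]
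Let $Y=\int_\Omega|\nabla\rho|^4(1+\rho)^{-2}dx$. For $k=w/(1+\rho)$ we have $k'=2(1+\rho)^{-3}-(1+\rho)^{-2}$. Thus \eqref{ibp} and $w\le1$ imply
\[Y\le3\mathcal K+4\int_\Omega w|\nabla^2\rho|\frac{|\nabla\rho|^2}{1+\rho}\,dx\le3\mathcal K+\frac Y2+12\mathcal K .\]
Hence $Y\le30\mathcal K$, which proves the first claim. The choice $k=-1/(1+\rho)$ gives $Y^{1/2}\le4\|\nabla^2\rho\|_{L^2}=4\|\Delta\rho\|_{L^2}$, and the second claim follows.
\end{proof}

Along smooth solutions of \eqref{sys} we have $\frac{d\mathcal F}{dt}=\mathcal P$, where
\[\mathcal P=\int_\Omega(\rho u\otimes u-\Pi):\nabla^2\varphi+\frac{(\dv(\rho u))^2}{1+\rho}+G\cdot\nabla\varphi\,dx .\]

\begin{lemma}\label{l:ent}
Assume (A1)--(A3). There are constants $c_1,C_1>0$ such that for all $0\le\rho\in H^2(\Omega)$ and $u\in H^1(\Omega;\mathbb R^d)$
\[\mathcal P+c_1\mathcal D\le C_1\mathcal R+C_1\int_\Omega1+\rho|u|^2+|\nabla\rho|^2\,dx .\]
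In particular, for $\sigma=1/C_1$, smooth solutions satisfy
\[\frac{d\mathcal E}{dt}+\sigma c_1\mathcal D\le C,\]
where $C$ depends only on the coefficients and on the initial mass and energy.
\end{lemma}

\begin{proof}
We begin with the convective terms. With $m=\rho u$,
\begin{align*}
\int_\Omega\rho u\otimes u:\nabla^2\varphi\,dx&=-\int_\Omega\dv m\;u\cdot\nabla\varphi+(u\cdot\nabla)u\cdot\nabla W\,dx,\\
\int_\Omega\frac{(\dv m)^2}{1+\rho}\,dx&=\int_\Omega\dv m\;u\cdot\nabla\varphi+\dv u\;u\cdot\nabla W+\rho w(\dv u)^2\,dx .
\end{align*}
Since $\dv\big((u\cdot\nabla)u-u\dv u\big)=2|Du|^2-|\nabla u|^2-(\dv u)^2$, their sum equals
\begin{multline*}
\int_\Omega W\big(2|Du|^2-|\nabla u|^2\big)+(\rho w-W)(\dv u)^2\,dx\\
\le4\int_\Omega\rho w|Du|^2\,dx-\frac12\int_\Omega\rho w|\nabla u|^2\,dx .
\end{multline*}
By the lower bound in (A1), the first term on the right is at most $4\mathcal R/c_0$.

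By Lemma \ref{l:cap} the capillary term is at most $-\kappa\mathcal Q/32$. The pressure contributes
\[\int_\Omega p(\rho)\Delta\varphi\,dx\le-p_0\gamma\int_\Omega\frac{\rho^{\gamma-1}}{1+\rho}|\nabla\rho|^2\,dx+C\int_\Omega|\nabla\rho|^2\,dx .\]
The viscous term has no sign. By \eqref{Sf}, \eqref{N} and Young's inequality,
\[\int_\Omega|\A(\rho)Du|\,|\nabla^2\varphi|\,dx\le(C_0\mathcal R)^{1/2}\Big(\int_\Omega wN^2\,dx\Big)^{1/2}\le\frac{\kappa}{128}\mathcal Q+C\mathcal R,\]
because $\int_\Omega wN^2dx\le2\mathcal Q$. For the friction, (A3) gives
\[|f||\nabla\varphi|\le f\cdot u+a|\nabla\varphi|^2+b|\nabla\varphi|^3\le f\cdot u+\frac{\kappa}{128}\frac{|\nabla\rho|^4}{(1+\rho)^2}+C|\nabla\rho|^2 .\]
Finally $\rho|\nabla V+Ju||\nabla\varphi|\le C(1+\rho|u|^2+|\nabla\rho|^2)$. Summation proves the first inequality. The second follows by adding the energy identity.
\end{proof}

\subsection{Compactness}
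The bound on $\nabla u$ degenerates at $\rho=0$. The next lemma takes the place of the weighted Aubin--Lions lemma of \cite{ZJ}, which is used in \cite{BHRW}. For $0<\delta<1$ we fix $\chi_\delta\in C_c^\infty((0,\infty))$ with $0\le\chi_\delta\le1$, $\chi_\delta=1$ on $[\delta,1/\delta]$ and $|s\chi_\delta'(s)|\le C$.

\begin{lemma}\label{l:comp}
Let $\rho_n\ge0$ be bounded in $L^\infty(0,T;H^1)$ with $\rho_n\to\rho$ a.e., and let $u_n\in L^2(0,T;H^1)$. Suppose that $\sqrt{\rho_n}u_n$ is bounded in $L^\infty(0,T;L^2)$ and $w(\rho_n)\nabla u_n$ in $L^2(Q_T)$. Suppose also that, for each trigonometric polynomial $\zeta$, the functions $\int_\Omega\rho_nu_n\cdot\zeta\,dx$ are bounded in $W^{1,4/3}(0,T)$ for large $n$. Then there is a measurable $u$ such that, along a subsequence,
\[u_n\to u\quad\text{a.e.\ on }\{\rho>0\},\qquad\rho_nu_n\to\rho u\quad\text{in }L^1(Q_T).\]
\end{lemma}

\begin{proof}
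Let $m_n=\rho_nu_n$. For fixed $\delta$, the product rule shows that $\chi_\delta(\rho_n)m_n$ is bounded in $L^2(0,T;W^{1,1})$. Since $s\le\delta(1+s^2)$ outside $[\delta,1/\delta]$, the Cauchy--Schwarz inequality gives
\[\|m_n-\chi_\delta(\rho_n)m_n\|_{L^1(Q_T)}\le C\sqrt\delta .\]
The Fej\'er means $F_k$ in $x$ are contractions on $L^1$ and satisfy $\|F_ky-y\|_{L^1}\le\tau_k\|\nabla y\|_{L^1}$ with $\tau_k\to0$. Therefore
\[\sup_n\|F_km_n-m_n\|_{L^1(Q_T)}\le C\sqrt\delta+C_\delta\tau_k .\]
For fixed $k$ the sequence $F_km_n$ is precompact by the Arzel\`a--Ascoli theorem. Hence a subsequence of $m_n$ converges to some $m$ in $L^1(Q_T)$ and a.e. The bound on $\sqrt{\rho_n}u_n$ implies $m=0$ on $\{\rho=0\}$. We set $u=m/\rho$ on $\{\rho>0\}$.
\end{proof}

\section{Main result}\label{s:main}

We consider initial data of finite energy, that is
\begin{equation}\label{data}
0\le\rho_0\in H^1(\Omega)\cap L^\gamma(\Omega),\qquad\sqrt{\rho_0}\,u_0\in L^2(\Omega;\mathbb R^d).
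\end{equation}
Pressure and capillarity enter the weak formulation through
\[B(\rho;\zeta)=\int_\Omega p(\rho)\dv\zeta+\kappa\Big(\rho\nabla\rho\cdot\nabla\dv\zeta+\tfrac12|\nabla\rho|^2\dv\zeta+\nabla\rho\otimes\nabla\rho:\nabla\zeta\Big)dx,\]
which equals $\int_\Omega(pI-\kappa K):\nabla\zeta\,dx$ for $\rho\in H^2$. As usual for degenerate viscosities, derivatives are defined by the product rule. If $w^2u$ and $\nabla W$ are weakly differentiable, we set
\begin{equation}\label{grad}
\nabla u=\frac{\nabla(w^2u)-2wu\otimes\nabla w}{w^2},\qquad
\nabla^2\rho=\frac{\nabla^2W-\nabla\rho\otimes\nabla w}{w}\qquad\text{on }\{\rho>0\},
\end{equation}
respectively. Both are set to zero on $\{\rho=0\}$.

\begin{definition}\label{d:weak}
A measurable pair $(\rho,u):\Omega\times(0,\infty)\to[0,\infty)\times\mathbb R^d$ is a weak solution to \eqref{sys} if the following holds.
\begin{itemize}
\item[(i)] For every $T>0$ we have $\rho\in L^\infty(0,T;H^1\cap L^\gamma)$, $\sqrt\rho\,u\in L^\infty(0,T;L^2)$ and $w^2u\in L^2(0,T;W^{1,4/3})$.
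\item[(ii)] $E(t)+\int_0^t\mathcal R\,ds\le E(\rho_0,u_0)$ for a.e.\ $t>0$.
\item[(iii)] For all smooth $\psi,\zeta$ with compact support in $\Omega\times[0,\infty)$,
\begin{equation}\label{wmass}
\int_0^\infty\!\!\int_\Omega\rho\,\pa_t\psi+\rho u\cdot\nabla\psi\,dx\,dt+\int_\Omega\rho_0\psi(0)\,dx=0,
\end{equation}
\begin{multline}\label{wmom}
\int_0^\infty\!\!\int_\Omega\rho u\cdot\pa_t\zeta+\big(\rho u\otimes u-\A(\rho)Du\big):\nabla\zeta+G\cdot\zeta\,dx\,dt\\
+\int_0^\infty B(\rho;\zeta)\,dt+\int_\Omega\rho_0u_0\cdot\zeta(0)\,dx=0 .
\end{multline}
\end{itemize}
\end{definition}

All terms are integrable by (i), (ii) and \eqref{Sf}. On the dry set the velocity enters only through the friction.

\begin{theorem}[Global existence]\label{t:main}
Let $d\in\{2,3\}$ and assume (A1)--(A3) and (F). For all initial data satisfying \eqref{data} there exists a weak solution to \eqref{sys}. For every $T>0$ it satisfies $W(\rho)\in L^2(0,T;H^2)$ and
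\begin{equation}\label{lin}
\int_0^T\mathcal D\,dt\le C(1+T),
\end{equation}
with $C$ independent of $T$. In particular this holds for the shallow water model \eqref{SW}--\eqref{ab} with $k_l+k_t>0$.
\end{theorem}

The proof has three parts. We solve a regularized system, show that Lemma \ref{l:ent} survives the regularization, and pass to the limit. Artificial mass diffusion and the Galerkin scheme are taken from the theory of compressible fluids, cf.\ \cite{FNP}.

\subsection{Regularization of system \eqref{sys}}
For $0<\eps<1$ and $m=\rho u$ we consider
\begin{equation}\label{reg}
\pa_t\rho+\dv j=0,\qquad\pa_tm=\dv\Sigma+G_\eps,
\end{equation}
where
\[j=m-\eps\nabla\rho,\qquad\Sigma=\Pi-u\otimes j+\eps\nabla u,\qquad G_\eps=G-\eps|u|^2u .\]
We choose smooth $\rho_0^\eps>0$ with $\rho_0^\eps\to\rho_0$ in $H^1\cap L^\gamma$, and smooth $u_0^\eps$ with $\sqrt{\rho_0^\eps}u_0^\eps\to\sqrt{\rho_0}u_0$ in $L^2$, both families being bounded in these norms. Let
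\[\mathcal R_\eps=\mathcal R+\eps\int_\Omega|\nabla u|^2+|u|^4+\kappa|\Delta\rho|^2\,dx .\]
In this subsection $C$ is independent of $\eps$ and of time.

\begin{lemma}\label{l:reg}
Let $T=1/\eps$. System \eqref{reg} has a distributional solution on $\Omega\times[0,T)$ with data $(\rho_0^\eps,\rho_0^\eps u_0^\eps)$ such that $\rho>0$ a.e.\ and
\begin{equation}\label{class}
\begin{gathered}
\rho\in L^2(0,T;H^2),\qquad u\in L^2(0,T;H^1)\cap L^4(Q_T),\\
\rho^{\gamma-2}|\nabla\rho|^2\in L^1(Q_T),\qquad m\in L^2(Q_T),\qquad\Sigma,G_\eps\in L^{4/3}(Q_T).
\end{gathered}
\end{equation}
For a.e.\ $t<T$ it satisfies
\begin{gather}
E(t)+\int_0^t\mathcal R_\eps\,ds\le E(\rho_0^\eps,u_0^\eps)+C\eps t,\label{en}\\
\|\rho(t)\|_{H^1\cap L^\gamma}+\|\sqrt\rho\,u(t)\|_{L^2}+\int_0^t\mathcal R_\eps\,ds\le C.\label{unif}
\end{gather}
\end{lemma}

\begin{proof}
Let $X_n$ be the space of vector-valued trigonometric polynomials of degree at most $n$, and $P_n$ the orthogonal projection onto it. For $\tilde u\in C([0,\tau];X_n)$ the linear equation $\pa_t\rho+\dv(\rho\tilde u)=\eps\Delta\rho$ has a unique solution with datum $\rho_0^\eps$. It depends continuously on $\tilde u$. All its spatial derivatives, and $1/\rho$, are bounded in terms of $\int_0^\tau\|\tilde u\|_{X_n}dt$. Since $u\mapsto P_n(\rho u)$ is invertible on $X_n$, we can define $u$ by
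\[\frac{d}{dt}P_n(\rho u)=P_n\big(\dv\Sigma+G_\eps\big)(\rho,\tilde u),\qquad u(0)=P_nu_0^\eps .\]
For small $\tau$ the continuous map $\tilde u\mapsto u$ sends a closed ball around the constant function $P_nu_0^\eps$ into an equi-Lipschitz subset of itself. Schauder's theorem gives a fixed point, and hence a local Galerkin solution $(\rho_n,u_n)$.

We test its two equations with $H'(\rho)-\kappa\Delta\rho+V-\frac12|u|^2$ and $u$, omitting the index $n$. This yields
\[\frac{dE}{dt}+\mathcal R_\eps+\eps\int_\Omega H''(\rho)|\nabla\rho|^2dx=\eps\int_\Omega\rho\Delta V\,dx .\]
Mass is conserved and $H''\ge p_0\gamma\rho^{\gamma-2}-C$. For $t\le1/\eps$ and large $n$, Gronwall's lemma therefore gives \eqref{unif}, and then \eqref{en} with $P_nu_0^\eps$ in place of $u_0^\eps$. It also bounds $\eps\rho^{\gamma-2}|\nabla\rho|^2$ in $L^1$. The $L^4$ bound on $u_n$ keeps $\rho_n$ smooth and away from zero, so that the energy bounds $u_n(t)$ in $X_n$. Thus the solution extends to $[0,T]$.

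We now let $n\to\infty$ with $\eps$ fixed. By the Gagliardo--Nirenberg inequality, $\rho_n$ is bounded in $L^{10}(Q_T)$, and $\nabla\rho_n$ and $\rho_n^{\gamma/2}$ are bounded in $L^{10/3}(Q_T)$. With \eqref{Sf} and H\"older's inequality we find that $m_n$ is bounded in $L^2(Q_T)$, $\Sigma_n$ in $L^{5/3}(Q_T)$ and $G_{\eps,n}$ in $L^{4/3}(Q_T)$. By the Aubin--Lions lemma a subsequence of $\rho_n$ converges in $L^2(0,T;H^1)\cap C([0,T];L^2)$. Moreover
\[-\frac{d}{dt}\int_\Omega\log\rho_n\,dx=\int_\Omega u_n\cdot\nabla\log\rho_n-\eps|\nabla\log\rho_n|^2\,dx\le\frac1{4\eps}\int_\Omega|u_n|^2\,dx,\]
so that the limit $\rho$ is positive a.e.\ by Fatou's lemma. By Lemma \ref{l:comp} we may assume that $\rho_n$, $\nabla\rho_n$ and $u_n$ converge a.e.\ in $Q_T$.

This identifies the limit of all terms except $\rho_n\Delta\rho_n$, $\A(\rho_n)Du_n$ and $\eps\nabla u_n$. Each of these is the product of a strongly and a weakly convergent sequence in $L^2(Q_T)$. Hence the limit solves \eqref{reg}. The estimates follow from Fatou's lemma and weak lower semicontinuity, applied in particular to $\A(\rho_n)^{1/2}Du_n$.
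\end{proof}

\begin{lemma}[A priori estimates]\label{l:apr}
The solution from Lemma \ref{l:reg} satisfies \eqref{lin} for all $T\le1/\eps$, with $C$ independent of $\eps$ and $T$.
\end{lemma}

\begin{proof}
We have to justify the test function $\nabla\varphi$. By Lemma \ref{l:cap} we have $N\in L^2(Q_T)$, and hence $\nabla\rho/\sqrt{1+\rho}\in L^4(Q_T)$. Together with (A1), \eqref{Sf} and \eqref{class} this shows
\begin{equation}\label{dom}
\frac{\Sigma+pI}{1+\rho},\quad\frac{\dv m}{\sqrt{1+\rho}},\quad\frac{\pa_t\rho}{\sqrt{1+\rho}}\ \in L^2(Q_T).
\end{equation}
Let $\theta\in C_c^\infty([0,\infty))$; we write $\theta,\theta'$ for $\theta(\rho),\theta'(\rho)$. For a test function $\zeta$, the product $\theta\zeta$ is bounded, its time derivative lies in $L^2$ and its gradient in $L^4$. By \eqref{class} and density it is admissible in the momentum equation. Therefore
\begin{equation}\label{cut}
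\pa_t(\theta m)=\dv(\theta\Sigma)-\theta'\Sigma\nabla\rho+\theta G_\eps+\theta'm\,\pa_t\rho,
\end{equation}
with initial value $\theta(\rho_0^\eps)\rho_0^\eps u_0^\eps$.

Let $X=L^2(0,T;H^1)\cap L^4(Q_T)$, with dual $X'=L^2(0,T;H^{-1})+L^{4/3}(Q_T)$. Then $\theta m\in X$, and $\pa_t(\theta m)\in X'$ by \eqref{dom} and \eqref{cut}. Choose $k\in C_c^\infty([0,\infty))$ with $k(s)=s$ near the support of $\theta$. Then $\nabla k(\rho)\in X$, and $\pa_t\nabla k(\rho)\in X'$ since $\pa_tk(\rho)\in L^2(Q_T)$. For two such functions the product rule in time holds, as one sees by mollification. When it is applied, the two terms $\theta'\pa_t\rho\;m\cdot\nabla\rho$ cancel. With $\xi=\theta\nabla\rho$ we obtain, in the sense of distributions,
\[\frac{d}{dt}\int_\Omega m\cdot\xi\,dx=\int_\Omega-(\Sigma+pI):\nabla\xi-\theta p'(\rho)|\nabla\rho|^2+G_\eps\cdot\xi-\theta\dv m\,\pa_t\rho\,dx .\]
Now take $\theta(s)=\beta(s/\ell)/(1+s)$ with $\ell\ge1$, where $\beta\in C_c^\infty([0,\infty))$ equals one on $[0,1]$. Then $|\xi|\le C|\nabla\varphi|$ and $|\nabla\xi|\le CN/(1+\rho)$ uniformly in $\ell$. By \eqref{class} and \eqref{dom}, dominated convergence applies as $\ell\to\infty$ and gives
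\[\frac{d\mathcal F}{dt}=\mathcal P-\eps\int_\Omega(u\otimes\nabla\rho+\nabla u):\nabla^2\varphi+\frac{\dv m\,\Delta\rho}{1+\rho}+|u|^2u\cdot\nabla\varphi\,dx .\]
By \eqref{N} the last integrand is bounded in modulus by
\[C\big(|u|N^{3/2}+|\nabla u|N+|u|^3N^{1/2}\big)\le C\big(|u|^4+|\nabla u|^2+N^2\big).\]
Lemmas \ref{l:cap} and \ref{l:ent} and \eqref{unif} now yield
\[\frac{d\mathcal F}{dt}+c_1\mathcal D\le C(1+\mathcal R_\eps).\]
Since $|\mathcal F|$ and $\int_0^T\mathcal R_\eps\,dt$ are bounded by \eqref{unif}, the claim follows by integration.
\end{proof}

\subsection{The limit $\eps\to0$}\label{s:limit}
We now prove Theorem \ref{t:main}. Denote the solutions from Lemma \ref{l:reg} by $(\rho_\eps,u_\eps)$ and write $w_\eps=w(\rho_\eps)$. We fix $T$, let constants depend on it, and pass to subsequences without relabelling. A di\-ag\-onal argument then gives a solution for all times. By \eqref{unif}, the artificial terms $\eps\nabla\rho_\eps$, $\eps u_\eps\otimes\nabla\rho_\eps$, $\eps\nabla u_\eps$ and $\eps|u_\eps|^2u_\eps$ tend to zero in $L^{4/3}(Q_T)$.

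\emph{Step 1: The density.} The sequence $\rho_\eps$ is bounded in $L^\infty(0,T;H^1)$, hence in $L^6(Q_T)$, and $\pa_t\rho_\eps$ is bounded in $L^\infty(0,T;W^{-1,3/2})$. Thus $\rho_\eps\to\rho$ in $C([0,T];L^2)$ and a.e. By Lemma \ref{l:apr}, $(\rho_\eps^{\gamma/2}-1)_+$ is bounded in $L^2(0,T;H^1)\cap L^\infty(0,T;L^2)$. Therefore $p(\rho_\eps)$ is bounded in $L^{5/3}(Q_T)$ and converges to $p(\rho)$ in $L^1(Q_T)$. Let $\mathcal V=\{\rho=0\}\cap Q_T$.

\emph{Step 2: The density gradient.} By Lemma \ref{l:apr}, $W(\rho_\eps)$ is bounded in $L^2(0,T;H^2)$. It converges in $L^2(Q_T)$, and by interpolation in $L^2(0,T;H^1)$. As $\nabla W(\rho_\eps)=w_\eps\nabla\rho_\eps$, we get $\nabla\rho_\eps\to\nabla\rho$ a.e.\ outside $\mathcal V$. The $L^2$ bound on $|\nabla\rho_\eps|^2/(1+\rho_\eps)$ shows that $|\nabla\rho_\eps|^2$ is bounded in $L^{3/2}(Q_T)$.

To treat $\mathcal V$, note that $\min(s,\delta)^2\le2\delta w(s)$ for $s\ge0$ and $\delta\le1$. Hence
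\[\iint_{\{\rho_\eps<\delta\}}|\nabla\rho_\eps|^2=-\iint_{Q_T}\min(\rho_\eps,\delta)\Delta\rho_\eps\le C\sqrt\delta\,\|\sqrt{w_\eps}\,\Delta\rho_\eps\|_{L^2(Q_T)}\le C\sqrt\delta .\]
The measure of $\mathcal V\cap\{\rho_\eps\ge\delta\}$ tends to zero, so that $\nabla\rho_\eps\to0$ in $L^2(\mathcal V)$. Altogether
\begin{equation}\label{strong}
\nabla\rho_\eps\to\nabla\rho\quad\text{strongly in }L^2(Q_T),
\end{equation}
and we can pass to the limit in $B(\rho_\eps;\zeta)$.

\emph{Step 3: The velocity.} By \eqref{Sf} and \eqref{unif}, both $f_\eps=f(\rho_\eps,u_\eps)$ and $\A(\rho_\eps)Du_\eps$ are bounded in $L^{4/3}(Q_T)$. The momentum equation and $w^2\le\rho w$ show that Lemma \ref{l:comp} applies. Thus $\rho_\eps u_\eps\to\rho u$ in $L^1(Q_T)$ and $u_\eps\to u$ a.e.\ outside $\mathcal V$.

Let $\omega_\delta:[0,\infty)\to[0,1]$ be smooth, zero on $[0,\delta/2]$ and one on $[\delta,\infty)$. The function $y_\eps=\omega_\delta(\rho_\eps)\sqrt{\rho_\eps}u_\eps$ satisfies
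\[|\nabla y_\eps|\le C_\delta\Big(\sqrt{\rho_\eps w_\eps}\,|\nabla u_\eps|+\sqrt{\rho_\eps}|u_\eps|\frac{|\nabla\rho_\eps|}{\sqrt{1+\rho_\eps}}\Big).\]
It is therefore bounded in $L^2(0,T;W^{1,4/3})\subset L^2(0,T;L^{12/5})$. Interpolation with $L^\infty(0,T;L^2)$ gives a bound in $L^{7/3}(Q_T)$. Since $y_\eps$ converges a.e.\ in $Q_T$,
\begin{equation}\label{away}
\omega_\delta(\rho_\eps)\sqrt{\rho_\eps}u_\eps\to\omega_\delta(\rho)\sqrt\rho\,u\quad\text{strongly in }L^2(Q_T).
\end{equation}
On $\{\rho_\eps<\delta\}$ we have $w_\eps\le\sqrt{\delta\rho_\eps}$. Hence also $w_\eps u_\eps\to wu$ in $L^2(Q_T)$.

\emph{Step 4: The viscous stress.} Consider the identities
\begin{align*}
w_\eps^2\nabla u_\eps&=\nabla(w_\eps^2u_\eps)-2w_\eps u_\eps\otimes\nabla w_\eps,\\
w_\eps\nabla^2\rho_\eps&=\nabla^2W(\rho_\eps)-\nabla\rho_\eps\otimes\nabla w_\eps .
\end{align*}
The left-hand sides are bounded in $L^2(Q_T)$, and $\nabla w_\eps$ is bounded in $L^4(Q_T)$. In particular $w_\eps^2u_\eps$ is bounded in $L^2(0,T;W^{1,4/3})$. By Steps 2 and 3 the right-hand sides converge in distributions to the numerators in \eqref{grad}. Let $\chi\in C_c((0,\infty))$. The factors $\chi(\rho_\eps)w_\eps^{-2}$ and $\chi(\rho_\eps)w_\eps^{-1}$ are bounded and converge a.e., so that
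\begin{equation}\label{weak}
\chi(\rho_\eps)\nabla u_\eps\rightharpoonup\chi(\rho)\nabla u,\qquad\chi(\rho_\eps)\nabla^2\rho_\eps\rightharpoonup\chi(\rho)\nabla^2\rho\qquad\text{weakly in }L^2(Q_T).
\end{equation}
We insert the weight $\chi_\delta^2$ in $\mathcal D$ and in the viscous part of $\mathcal R$, use lower semicontinuity, and let $\delta\to0$. This proves \eqref{lin} for the limit, and for $t\le T$
\[\iint_{Q_t}\A(\rho)Du:Du\le\liminf_{\eps\to0}\iint_{Q_t}\A(\rho_\eps)Du_\eps:Du_\eps .\]
By \eqref{Sf} and the $L^6$ bound on $\rho_\eps$,
\[\|(1-\chi_\delta(\rho_\eps))\A(\rho_\eps)Du_\eps\|_{L^1(Q_T)}\le C\sqrt\delta,\]
and the same holds for the limit. With \eqref{weak} we conclude that $\A(\rho_\eps)Du_\eps$ converges to $\A(\rho)Du$ in distributions.

\emph{Step 5: The friction.} Let $\bar f$ be the weak limit of $f_\eps$ in $L^{4/3}(Q_T)$. Outside $\mathcal V$ we have $\bar f=f(\rho,u)$, and Fatou's lemma applies to $f_\eps\cdot u_\eps$. It remains to define $u$ on $\mathcal V$. If $a(0)=b(0)=0$, then \eqref{Sf} gives $\bar f=0$ on $\mathcal V$, and we set $u=0$ there.

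Otherwise $f(s,\cdot)$ is a bijection of $\mathbb R^d$ for all $s$ in some interval $[0,\delta_0]$. We define $u$ on $\mathcal V$ by $f(0,u)=\bar f$, and a continuous function $\Psi\ge0$ by $\Psi(s,f(s,v))=f(s,v)\cdot v$. It is radial in its second argument, with radial derivative
\[\frac32|v|+\frac{a|v|}{2(a+2b|v|)} .\]
This is nonnegative and increasing in $|v|$, so that $\Psi(s,\cdot)$ is convex. For such integrands, $\iint\Psi(s_\eps,y_\eps)$ is lower semicontinuous under a.e.\ convergence of $s_\eps$ and weak $L^1$ convergence of $y_\eps$, see \cite{Io}. We apply this on $\mathcal V\cap Q_t$ to $\min(\rho_\eps,\delta_0)$ and $f_\eps1_{\{\rho_\eps\le\delta_0\}}$.

In both cases $\bar f=f(\rho,u)$ a.e.\ in $Q_T$ and $\iint_{Q_t}f(\rho,u)\cdot u\le\liminf\iint_{Q_t}f_\eps\cdot u_\eps$. Fatou's lemma also gives $E(t)\le\liminf E(\rho_\eps(t),u_\eps(t))$ for a.e.\ $t$. Thus \eqref{en} implies the energy inequality. We have now verified (i), (ii) and \eqref{wmass} in Definition \ref{d:weak}.

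\emph{Step 6: The convective term.} This is the only step that uses (F). Given $\Lambda\ge1$, there is $\delta>0$ such that for each $s\in(0,\delta)$ either $a(s)\ge\Lambda s$ or $b(s)\ge\Lambda s^{3/2}$. With $y=\sqrt{\rho_\eps}|u_\eps|$ this means that $f_\eps\cdot u_\eps\ge\Lambda\min(y^2,y^3)$ on $\{\rho_\eps<\delta\}$. Since $y^2\le\Lambda^{-2/3}+\Lambda^{1/3}\min(y^2,y^3)$, we obtain
\[\iint_{\{\rho_\eps<\delta\}}\rho_\eps|u_\eps|^2\le C\Lambda^{-2/3}.\]
Together with \eqref{away} this shows that $\sqrt{\rho_\eps}u_\eps\to\sqrt\rho\,u$ in $L^2(Q_T)$. Hence every term of the momentum equation converges, and \eqref{wmom} holds. \qed

\subsection{Existence without friction}
Without (F) our estimates do not exclude a concentration of kinetic energy on the dry set. We still obtain the momentum balance with test functions that vanish on this set. A formulation of this kind was introduced in \cite{BDL} for the stress $2\nu\rho Du$.

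\begin{theorem}\label{t:nofr}
Assume (A1)--(A3) and \eqref{data}; in particular $f=0$ is allowed. Then there is a pair $(\rho,u)$ with all properties stated in Theorem \ref{t:main}, except that \eqref{wmom} is replaced by the following. For every $\theta\in C_c^\infty((0,\infty))$,
\[\pa_t(\theta(\rho)\rho u)+\dv\big(\theta(\rho)(\rho u\otimes u-\Pi)\big)+\theta'(\rho)\big(\rho^2u\dv u+\Pi\nabla\rho\big)=\theta(\rho)G\]
holds in distributions, with initial value $\theta(\rho_0)\rho_0u_0$.
\end{theorem}

\begin{proof}
Steps 1--5 remain valid, and it suffices to pass to the limit in \eqref{cut}. For the regularized solution,
\[-\Sigma\nabla\rho+m\,\pa_t\rho=-\Pi\nabla\rho-\rho^2u\dv u+\eps\big(u(\rho\Delta\rho-|\nabla\rho|^2)-\nabla u\nabla\rho\big).\]
On the set where $\rho_\eps\in\operatorname{supp}\theta$, the functions $u_\eps$, $\nabla u_\eps$, $\nabla^2\rho_\eps$ and $|\nabla\rho_\eps|^2$ are bounded in $L^2$. Hence the terms of order $\eps$ vanish in the limit. Let $\chi\in C_c((0,\infty))$. By \eqref{strong} and \eqref{weak}, $\chi(\rho_\eps)\Pi_\eps$ and $\chi(\rho_\eps)\dv u_\eps$ converge weakly in $L^2(Q_T)$ to $\chi(\rho)\Pi$ and $\chi(\rho)\dv u$. By \eqref{strong} and \eqref{away}, $\nabla\rho_\eps$ and $\chi(\rho_\eps)u_\eps$ converge strongly in $L^2(Q_T)$. With Step 5 this identifies all remaining terms.
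\end{proof}

\section{Weak-strong uniqueness}\label{s:ws}

Finally we show that, under laminar friction, a smooth positive solution of the shallow water model is unique among all solutions in the sense of Definition \ref{d:weak}. We use the relative energy of \cite{GLT}.

\begin{theorem}\label{t:ws}
Consider \eqref{SW}, \eqref{friction} with $V\in C^2(\Omega)$, Lipschitz continuous $a,b\ge0$ and $a(0)>0$. Let $(r,U)$ be a smooth solution on $\Omega\times[0,T]$ with $r>0$. Then every weak solution with the same initial data coincides with $(r,U)$ a.e.\ in $Q_T$.
\end{theorem}

\begin{proof}
Let $\eta=\rho-r$, $z=u-U$, $L=g-\kappa\Delta$, $M=2\nu(DU+\dv U\,I)$ and
\[\mathcal H=\frac12\int_\Omega\rho|z|^2+g\eta^2+\kappa|\nabla\eta|^2\,dx .\]
Since $a(\rho)+\rho$ is bounded below by a positive constant,
\begin{equation}\label{z}
\|z\|_{L^2}^2\le C\int_\Omega a(\rho)|z|^2dx+C\mathcal H,
\end{equation}
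and in particular $u\in L^2(Q_T)$. By \eqref{grad} and the product rule,
\[\nabla(\chi_\delta(\rho)\rho z)=\chi_\delta(\rho)\rho\nabla z+\big(\chi_\delta(\rho)+\rho\chi_\delta'(\rho)\big)z\otimes\nabla\rho .\]
We test this with the symmetric matrix $M$ and let $\delta\to0$. As $\rho|Dz|$ and $|z||\nabla\rho|$ are integrable, we get for a.e.\ $t$
\begin{equation}\label{M}
\int_\Omega\rho M:Dz\,dx=-\int_\Omega z\cdot\dv(\rho M)\,dx .
\end{equation}
Here $p(s)=gs^2/2$, so that $B(\rho;U)=-\int_\Omega\rho U\cdot\nabla L\rho\,dx$ for smooth $\rho$ of any sign. With $\pa_tr=-\dv(rU)$ this gives
\begin{equation}\label{B}
B(\rho;U)+\int_\Omega\rho U\cdot\nabla Lr+\eta\,L\pa_tr\,dx=B(\eta;U).
\end{equation}
By density, \eqref{B} holds for all $\rho\in H^1$.

We now combine the energy inequality with \eqref{wmom} for $\zeta=U$ and with \eqref{wmass} for $\psi=\frac12|U|^2-Lr-V$, both cut off at time $t$. We insert \eqref{B} and
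\[\pa_tU+(U\cdot\nabla)U=-\nabla(Lr+V)-JU+\frac1r\big(\dv(rM)-f(r,U)\big).\]
The terms containing $V$ and $J$ cancel, and for a.e.\ $t$
\begin{align*}
\mathcal H(t)\le&-\int_0^tB(\eta;U)\,ds-\iint_{Q_t}\rho z\otimes z:\nabla U\\
&-\iint_{Q_t}\Big(\A(\rho)Du:Dz+\frac\rho r\,z\cdot\dv(rM)\Big)
-\iint_{Q_t}\Big(f(\rho,u)-\frac\rho rf(r,U)\Big)\cdot z .
\end{align*}
The first line is at most $C\int_0^t\mathcal H\,ds$. For the viscous terms we use $\A(\rho)Du:Dz\ge\rho M:Dz$, identity \eqref{M} and
\[\frac\rho r\dv(rM)-\dv(\rho M)=M\Big(\frac\eta r\nabla r-\nabla\eta\Big).\]
For the friction we use
\[\big(f(\rho,u)-f(\rho,U)\big)\cdot z\ge a(\rho)|z|^2,\qquad\Big|f(\rho,U)-\frac\rho rf(r,U)\Big|\le C|\eta| .\]
Altogether
\[\mathcal H(t)+\iint_{Q_t}a(\rho)|z|^2\le C\int_0^t\mathcal H+\mathcal H^{1/2}\|z\|_{L^2}\,ds .\]
By \eqref{z}, Young's inequality and Gronwall's lemma, both terms on the left vanish. Hence $\eta=0$, and $z=0$ by \eqref{z}.
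\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} P.~Antonelli and S.~Spirito. Global existence of weak solutions to the Navier--Stokes--Korteweg equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 39 (2022).

\bibitem{Br} D.~Bresch. Shallow-water equations and related topics. In \emph{Handbook of Differential Equations: Evolutionary Equations}, vol.~5, Elsevier, 2009.

\bibitem{BD1} D.~Bresch and B.~Desjardins. Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model. \emph{Comm. Math. Phys.} 238 (2003).

\bibitem{BD2} D.~Bresch and B.~Desjardins. On the construction of approximate solutions for the 2D viscous shallow water model and for compressible Navier--Stokes models. \emph{J. Math. Pures Appl.} 86 (2006).

\bibitem{BDL} D.~Bresch, B.~Desjardins and C.-K.~Lin. On some compressible fluid models: Korteweg, lubrication, and shallow water systems. \emph{Comm. Partial Differential Equations} 28 (2003).

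\bibitem{BVY} D.~Bresch, A.~Vasseur and C.~Yu. Global existence of entropy-weak solutions to the compressible Navier--Stokes equations with non-linear density dependent viscosities. \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{BHRW} M.~Burger, S.~Hittmeir, H.~Ranetbauer and M.-T.~Wolfram. Lane formation by side-stepping. \emph{SIAM J. Math. Anal.} 48 (2016); arXiv:1507.08491.

\bibitem{DGG} R.~Dal Passo, H.~Garcke and G.~Gr\"un. On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions. \emph{SIAM J. Math. Anal.} 29 (1998).

\bibitem{DD} R.~Danchin and B.~Desjardins. Existence of solutions for compressible fluid models of Korteweg type. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001).

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y and H.~Petzeltov\'a. On the existence of globally defined weak solutions to the Navier--Stokes equations. \emph{J. Math. Fluid Mech.} 3 (2001).

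\bibitem{GP} J.-F.~Gerbeau and B.~Perthame. Derivation of viscous Saint-Venant system for laminar shallow water; numerical validation. \emph{Discrete Contin. Dyn. Syst. Ser. B} 1 (2001).

\bibitem{GL} P.~Germain and P.~G.~LeFloch. Finite energy method for compressible fluids: the Navier--Stokes--Korteweg model. \emph{Comm. Pure Appl. Math.} 69 (2016).

\bibitem{GLT} J.~Giesselmann, C.~Lattanzio and A.~E.~Tzavaras. Relative energy for the Korteweg theory and related Hamiltonian flows in gas dynamics. \emph{Arch. Ration. Mech. Anal.} 223 (2017).

\bibitem{Ha} B.~Haspot. Existence of global weak solution for compressible fluid models of Korteweg type. \emph{J. Math. Fluid Mech.} 13 (2011).

\bibitem{Io} A.~D.~Ioffe. On lower semicontinuity of integral functionals I. \emph{SIAM J. Control Optim.} 15 (1977).

\bibitem{KLN} G.~Kitavtsev, P.~Lauren\c{c}ot and B.~Niethammer. Weak solutions to lubrication equations in the presence of strong slippage. \emph{Methods Appl. Anal.} 18 (2011).

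\bibitem{LX} J.~Li and Z.~Xin. Global existence of weak solutions to the barotropic compressible Navier--Stokes flows with degenerate viscosities. arXiv:1504.06826.

\bibitem{Ma} F.~Marche. Derivation of a new two-dimensional viscous shallow water model with varying topography, bottom friction and capillary effects. \emph{Eur. J. Mech. B Fluids} 26 (2007).

\bibitem{MN} A.~Matsumura and T.~Nishida. The initial value problem for the equations of motion of viscous and heat-conductive gases. \emph{J. Math. Kyoto Univ.} 20 (1980).

\bibitem{MWW} A.~M\"unch, B.~Wagner and T.~P.~Witelski. Lubrication models with small to large slip lengths. \emph{J. Engrg. Math.} 53 (2005).

\bibitem{VY} A.~Vasseur and C.~Yu. Existence of global weak solutions for 3D degenerate compressible Navier--Stokes equations. \emph{Invent. Math.} 206 (2016).

\bibitem{ZJ} N.~Zamponi and A.~J\"ungel. Analysis of degenerate cross-diffusion population models with volume filling. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017).

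\end{thebibliography}

\end{document}
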